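# Derived equivalence of tame symmetric algebras with a large Cartan invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $c$ with the following property. A connected symmetric algebra over an algebraically closed field, having a Cartan invariant greater than $c$, is tame if and only if it is derived equivalent to a deformed Brauer graph algebra. These algebras are given by explicit quivers and relations. No assumption is made on the quiver, the growth, the periodicity of modules or the characteristic.

## 1 Introduction

This paper concerns the classification of tame symmetric algebras up to derived equivalence. For symmetric special biserial algebras, that is, Brauer graph algebras, Antipov [2] found a system of invariants and proved that it is complete in genus $0$. Opper and Zvonareva [17] proved completeness in every genus; see also [3, 16]. The other classification results known to us also start from a structural hypothesis. It may be polynomial growth (see [22]), or a condition on the quiver, the Auslander–Reiten quiver or the periods of simple modules [7, 8, 12].

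We assume only that one Cartan invariant is large, and show that tameness then forces a Brauer complex to exist.

- In Section 2 we define deformed Brauer graph algebras and show that they are tame. They combine the triangle relations of Erdmann and Skowroński [8, 9] with the idempotent loops of skew Brauer graph algebras (see [23]).
- In Section 3 we collect the restrictions imposed by tameness that we need.
- In Section 4 we attach a nodal order to a large Cartan invariant, using a theorem of Drozd [6]. Elementary tilting complexes then bring every vertex of the quiver onto this order. This step is modelled on [2, Lemma 5.2], where one vertex of a Brauer graph is made incident with all edges.
- In Section 5 we find the relations of the resulting algebra. We conclude that **a connected tame symmetric algebra with a Cartan invariant greater than an absolute constant $c$ is derived equivalent to a deformed Brauer graph algebra** (Theorem 5.5). In particular, any exception with $n$ simple modules has dimension at most $cn^2$.

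The constant comes from a compactness argument and is not computed. We do not classify the algebras whose Cartan invariants are all at most $c$, and we do not decide which deformed algebras are derived equivalent to one another.

Throughout, $k$ is an algebraically closed field and algebras are basic. We write $J$ for the radical and $e_i$ for the primitive idempotents, which we also call vertices. A *corner* of $\Lambda$ is an algebra $e\Lambda e$, where $e$ is a sum of some of the $e_i$. Paths are composed from left to right. Finite representation type counts as tame.

## 2 Deformed Brauer graph algebras

### 2.1 Definitions and constructions

We describe a Brauer graph $\Gamma$ by its extended quiver $Q$. Exactly two arrows start, and exactly two end, at each vertex of $Q$. We write $\bar\alpha$ for the other arrow with the same source as $\alpha$. We are given a permutation $g$ of the arrows such that $g(\alpha)$ starts where $\alpha$ ends, and a multiplicity $m\ge1$ for each $g$-orbit. Put $f(\alpha)=\overline{g(\alpha)}$. The $g$-orbits, the vertices of $Q$ and the $f$-orbits are respectively the vertices, edges and faces of the Brauer complex of [2].

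A path is *straight* if any two consecutive arrows in it have the form $\alpha,g(\alpha)$. Let $B_\alpha$ be the straight path which starts with $\alpha$ and goes $m$ times around its $g$-orbit. Let $B'_\alpha$ be $B_\alpha$ without its last arrow.

Choose a set of loops $\varepsilon$ with $f(\varepsilon)=\varepsilon$, at most one at each vertex, and call them *special*. They have weight $0$. Any other arrow $\alpha$ has weight $\omega(\alpha)=1/L$, where $L$ is the number of non-special arrows in $B_\alpha$, counted with repetition. Thus every $B_\alpha$ has weight $1$.

For each non-special $\alpha$ choose $\lambda_\alpha,\mu_\alpha\in k$, subject to two conditions:

- $\lambda_{f(\alpha)}=\lambda_\alpha$, and $\lambda_\alpha=0$ unless $f^3(\alpha)=\alpha$ and the path $\alpha f(\alpha)f^2(\alpha)$ has weight less than $1$;
- $\mu_\alpha=0$ unless the path $\alpha f(\alpha)$ is closed and has weight less than $1$.

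**Definition 2.1.** The *deformed Brauer graph algebra* $D$ is the quotient of $kQ$ by the following relations:

1. $\varepsilon^2=\varepsilon$ for special $\varepsilon$;
2. $\alpha f(\alpha)=\lambda_\alpha B'_{\bar\alpha}+\mu_\alpha B_\alpha$ for non-special $\alpha$;
3. $B_\alpha=B_{\bar\alpha}$ for all $\alpha$;
4. every path of weight greater than $1$ is zero.

If there are no special loops and all the scalars vanish, this is the Brauer graph algebra of $\Gamma$. A vertex carrying a special loop gives two simple modules.

### 2.2 Basis and representation type

**Proposition 2.2.** *The trivial paths, the nontrivial proper initial subpaths of the $B_\alpha$, and one path $B_\alpha$ for each vertex of $Q$ form a basis of $D$. The algebra $D$ degenerates to the Brauer graph algebra of $\Gamma$, and is tame.*

*Proof.* Read the relations as reduction rules. In (3) choose one direction at each vertex, taking $B_{\bar\varepsilon}\to B_\varepsilon$ when $\varepsilon$ is special. No rule lowers the weight, and rule (2) raises it. In weight at most $1$, rule (3) applies only to a path $B_\alpha$, possibly with special loops attached. So reduction terminates, and the irreducible paths are those listed.

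An ambiguity of weight greater than $1$ reduces to zero either way. The others are $\varepsilon^3$, $B_{\bar\varepsilon}\varepsilon$ and $\alpha f(\alpha)f^2(\alpha)$. Both reductions of these lead to $\varepsilon$, $B_\varepsilon$ and $\lambda_\alpha B_\alpha$ respectively. The diamond lemma [4] gives the basis.

Now give the special loops a small negative rational weight, and adjust the other weights so that each $B_\alpha$ keeps weight $1$. Rules (1) and (2) strictly raise the new weight. So the product of two basis paths is their product in the Brauer graph algebra plus basis paths of larger weight. Rescaling the basis according to weight gives the degeneration. Brauer graph algebras are tame [25], and an algebra with a tame degeneration is tame [10]. ∎

## 3 Consequences of tameness

We use the following known facts.

**(T1)** Suppose that a variety $X$ parametrizes a family of $d$-dimensional modules, and that each isomorphism class occupies a subset of dimension at most $h$. We say that the family has at least $\dim X-h$ parameters. An algebra is tame if and only if $\dim X-h\le d$ for all such families [10, 18]. For each $d$ this is a first-order condition on the structure constants. Hence an ultraproduct of tame algebras of bounded dimension is tame; see also [13].

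**(T2)** Factor algebras, corners and opposites of tame algebras are tame. Corners of symmetric algebras are symmetric. An algebra derived equivalent to a symmetric algebra is symmetric and has the same representation type [14, 19].

**(T3)** By Erdmann's list [7, Theorem III.1], a tame local symmetric algebra has one of three forms:

- $k[x]/(x^a)$;
- $k[x,y]/(xy,x^a-y^b)$;
- an algebra of dimension $4a$ whose quotient by $J^{2a-1}$ is $k\langle x,y\rangle/\big((x^2,y^2)+(x,y)^{2a-1}\big)$.

**(T4)** The category of pairs consisting of a finite-dimensional $k[y]/(y^7)$-module and a submodule is wild [20, 21].

For an ideal $I\subseteq J$ put $\operatorname{top}I=I/(JI+IJ)$. The *graph of $I$* has two nodes $i',i''$ for each vertex $i$, and $\dim e_i(\operatorname{top}I)e_l$ edges between $i'$ and $l''$.

**Lemma 3.1.** *If $\Lambda$ is tame, the graph of $I$ has no double edge which shares a node with a third edge.*

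*Proof.* We may assume that $JI=IJ=0$. Let $P=\bigoplus(e_i\Lambda)^{d_i}$, and choose subspaces $U_l\subseteq PIe_l$ of dimension $c_l$. The module $P/\bigoplus U_l$ has projective cover $P$, and $\operatorname{Aut}P$ acts on $PI$ through $\prod GL_{d_i}(k)$. So this family has at least $-q(d,c)$ parameters, where $q$ is the Tits form of the graph.

On a triple edge, $q\le-1$ at the vector $(1,1)$. On a double edge with one adjacent edge, $q\le-1$ at $(2,2,1)$. Multiples of these vectors give quadratically many parameters in linearly growing dimension, contrary to (T1). ∎

**Lemma 3.2.** *If $\Lambda$ is tame, then $e_i\Lambda e_j$ is generated by at most four elements as a right $e_j\Lambda e_j$-module, and also as a left $e_i\Lambda e_i$-module.*

*Proof.* By duality it is enough to prove the first claim, and we may assume $i\ne j$. Pass to the corner on $i,j$ and factor out the ideal generated by $e_j\Lambda e_i$ and $e_jJe_j$. The dimension of $E=e_i\Lambda e_j$ is now the number of generators in question.

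Suppose that $\dim E\ge5$. Choose $x_1,\dots,x_5\in E$ representing five factors of a composition series of $E$ over $e_i\Lambda e_i$. For $d$-dimensional subspaces $U_1,\dots,U_5$ of $k^{2d}$, form the module
$$(e_i\Lambda)^{2d}\Big/\bigoplus_a U_a\otimes x_a .$$
An automorphism of $(e_i\Lambda)^{2d}$ acts on all five layers through the same element of $GL_{2d}(k)$. So the family has at least $5d^2-4d^2$ parameters, contrary to (T1). ∎

## 4 Nodal orders and elementary tilting complexes

### 4.1 Nodal orders

An *order* is a $k$-subalgebra of $M_r(k((z)))$ which lies between two full $k[[z]]$-lattices. A *hereditary* order is the stabilizer of a chain of lattices closed under multiplication by $z^{\pm1}$. A basic order $\mathcal O$ with radical $\mathfrak J$ is *nodal* if it lies in a hereditary order $H$ with the same radical, and $\dim(H/\mathfrak J)e_i\le2$ for all $i$.

Drozd's theorem [6] (see also [5]) gives the following: *an order all of whose finite-dimensional factor algebras are tame is nodal.*

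**Lemma 4.1.**

1. *If $\mathcal O$ is nodal and preserves a lattice $V$, then $z^2\operatorname{End}V\subseteq H$ and $z^3\operatorname{End}V\subseteq\mathcal O$.*
2. *If any three vertices of a basic order lie in a nodal corner, then the order is nodal.*

*Proof.* 1. Put $V'=HV$. Since $zH\subseteq\mathfrak J$, we have $zV'\subseteq V\subseteq V'$, and so $z\operatorname{End}V\subseteq\operatorname{End}V'$. The lattice $V'$ belongs to the chain of $H$, so $z\operatorname{End}V'\subseteq H$. Both inclusions follow.

2. Put
$$H=\{h:\operatorname{tr}(h\mathfrak J)\subseteq zk[[z]]\}.\tag{4.1}$$
For a nodal order this formula gives the hereditary overorder, as one sees from its block matrix form. The formula also commutes with passing to corners. Therefore $\mathfrak J$ is a lattice, $H$ is a ring, $\mathfrak J$ is an ideal of $H$, and $\dim(H/\mathfrak J)e_i\le2$, because each of these assertions can be tested on three vertices.

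Take a maximal chain of $H$-lattices, with stabilizer $H_0\supseteq H$. The topologically nilpotent ideal $\mathfrak J$ annihilates its simple factors, so $\mathfrak J\subseteq\operatorname{rad}H_0$. Now (4.1) gives $H_0\subseteq H$. Thus $H=H_0$, and $\mathfrak J=\operatorname{rad}H_0$ by duality. ∎

### 4.2 The order attached to a vertex

**Definition 4.2.** A *long vertex of depth $m$* of $\Lambda$ is a vertex $j$ together with the following data. We are given a free $k[z]/(z^m)$-module $W$ of rank $1$ or $2$, and a homomorphism $e_j\Lambda e_j\to\operatorname{End}W$ whose image contains $z\operatorname{End}W$. We put
$$M=\Lambda e_j\otimes_{e_j\Lambda e_j}W,\qquad M_i=e_iM.$$

Let $\Lambda$ be tame and symmetric. For each $m$, any vertex with $\dim e_j\Lambda e_j$ sufficiently large is long of depth $m$. Indeed, in the first two cases of (T3) we let $x$ act as $z$ and $y$ as $0$, where $a\ge b$. In the third case we let $x,y$ act as $E_{12}$ and $zE_{21}$. By Lemma 3.2, each $M_i$ has at most eight generators over $k[z]$.

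We first study limits. Consider a sequence of tame symmetric algebras $\Lambda_\nu$, over possibly different fields. Suppose that each has at most four vertices and a long vertex of depth $m_\nu$, with $m_\nu\to\infty$. Fix a non-principal ultrafilter, and let $K$ be the ultraproduct of the fields.

Let $\hat M$ be the inverse limit over $h$ of the ultraproducts of the modules $M_\nu/z^hM_\nu$. It is a finitely generated $K[[z]]$-module. Let $\hat V$ be its torsion-free quotient. Let $R\subseteq\operatorname{End}_{K[[z]]}\hat V$ be the closure of the image of the ultraproduct of the $\Lambda_\nu$. By (T1), $R$ is an inverse limit of tame algebras. Below, ideals of $R$ are taken to be closed.

**Lemma 4.3.** *No nonzero vector of $\hat V$ is annihilated by $e_jR$, and $R$ is a nodal order.*

*Proof.* Write $V_i=e_i\hat V$. We have $e_jRe_j\supseteq z\operatorname{End}V_j$, and $e_iRe_jV_j$ spans $V_i$. Hence
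$$e_iRe_j\supseteq z\operatorname{Hom}(V_j,V_i).\tag{4.2}$$
Suppose that $U=\{v\in V_i:e_jRv=0\}$ is nonzero. Then $i\ne j$, and there are two cases.

*Case 1: $U\ne V_i$.* Then $e_jRe_i\neq0$. The elements of $e_iRe_i$ which map $V_i$ into $U$ and annihilate $U$ form an ideal of square zero. By (4.2) it is infinite-dimensional.

But by (T3), $e_iRe_i$ is finite-dimensional, or a factor of $K[[x,y]]/(xy)$, or a factor of $K\langle\!\langle x,y\rangle\!\rangle/(x^2,y^2)$. The last ring is a prime order whose proper factors are finite-dimensional. None of these rings has such an ideal.

*Case 2: $U=V_i$.* Then $e_jRe_i=0$. Pass to the corner on $i,j$ and put $N=e_iRe_j$. Both $N$ and $e_jRe_j$ are infinite-dimensional. By Lemma 3.2, so is $e_iRe_i$.

For every $d\ge1$, the components $(i,i)$, $(i,j)$ and $(j,j)$ of $J^d/J^{d+1}$ are therefore nonzero. By Lemma 3.1 they are one-dimensional. Thus $e_iRe_i=K[[y]]$ and $e_jRe_j=K[[x]]$, and $N$ is a quotient of $K[[x,y]]$ which is a power series ring in $x$ or in $y$. Passing to the opposite algebra if necessary, we may assume $N=K[[y]]$.

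A left module over the corner is now a $K[[x]]$-linear map from a $K[[x]]$-module to a $K[[y]]$-module. Inclusions of $K[y]/(y^7)$-submodules form a full subcategory, which is wild by (T4). This contradiction proves the first assertion.

It follows that $e_jRe_l$ contains a full lattice of $\operatorname{Hom}(V_l,V_j)$ for every $l$. Together with (4.2), this shows that $R$ is an order. It is nodal by Drozd's theorem. ∎

**Proposition 4.4.** *There are absolute constants $c_0$ and $m_0>3c_0+14$ with the following property. Let $\Lambda$ be tame and symmetric, with a long vertex of depth $m\ge m_0$.*

1. *Every cyclic direct summand of the $k[z]$-module $M$ has length at most $c_0$ or at least $m-c_0$.*
2. *There is a surjection $\pi:\Lambda\to\mathcal O/z^{12}H$, with $\mathcal O$ nodal, such that $\pi(e_i)\ne0$ exactly when $z^{c_0}M_i\ne0$.*

*Proof.* 1. The module $M_i$ depends only on the corner on $i,j$. If no $c_0$ exists, there is a sequence of such corners in which $M_i$ has a summand of length $d_\nu$, where $d_\nu\to\infty$ and $m_\nu-d_\nu\to\infty$. The generators of these summands define a nonzero vector of $\hat V$. The algebra $\Lambda_\nu$ maps such a generator, in the component $W$, into $z^{m_\nu-d_\nu}W$. So the limit vector is annihilated by $e_jR$, contrary to Lemma 4.3.

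2. By part 1, $V=z^{c_0}M/z^{c_0+14}M$ is free over $k[z]/(z^{14})$. Choose a basis compatible with the $e_i$. Let $\mathcal O\subseteq M_r(k[[z]])$ be the preimage of the image of $\Lambda$ in $\operatorname{End}V$.

We claim that, for $m$ large, every corner of $\mathcal O$ on at most four vertices including $j$ is nodal. Otherwise take the limit of a sequence of counterexamples. By part 1, $z^{c_0}\hat M\cong\hat V$. By Lemmas 4.3 and 4.1, $R$ is nodal and is the full preimage of its reduction modulo $z^{14}$. The matrix size is bounded, so by (4.1) having a nodal preimage is a first-order property of this reduction. It therefore holds for almost all terms of the sequence, a contradiction.

By Lemma 4.1, $\mathcal O$ is nodal and $z^{14}M_r(k[[z]])\subseteq z^{12}H$. This gives $\pi$. ∎

### 4.3 Elementary tilting complexes

Put $P_i=e_i\Lambda$. Let $P_i\to E$ be a minimal left approximation by sums of the $P_l$ with $l\neq i$, and let $T_i$ be its cone. Over a symmetric algebra, $T_i\oplus\bigoplus_{l\ne i}P_l$ is a basic tilting complex [1]. We call it *elementary*, as in [2]. Its endomorphism algebra has the same corner as $\Lambda$ on the vertices $l\ne i$.

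**Proposition 4.5.** *Let $\Lambda$ be connected, tame and symmetric, with $n$ vertices and a long vertex $j$ of depth $m\ge m_0$. At most $n-1$ elementary tilting complexes, taken at vertices other than $j$, lead to an algebra for which $\pi(e_i)\neq0$ for all $i$.*

*Proof.* Let $S=\{i:z^{c_0}M_i\ne0\}$, so that $j\in S$. Suppose that $S$ is not the set of all vertices. Since $\Lambda$ is connected and its Cartan matrix is symmetric, there is an irreducible map of projectives $P_i\to P_l$ with $i\notin S$ and $l\in S$. Then $P_l$ is a summand of $E$.

Tilt at $i$. The long vertex, and all the modules $M_h$ with $h\ne i$, are unchanged. We have
$$\operatorname{Hom}(P_j,T_i)=\operatorname{coker}\big(\operatorname{Hom}(P_j,P_i)\to\operatorname{Hom}(P_j,E)\big).$$
So the new module $M_i$ maps onto the cokernel of a map from the old $M_i$ to $M_l$.

If $z^{c_0}$ annihilated this cokernel, then $z^{2c_0}M_l=0$. But $M_l$ has a summand of length at least $m-c_0>2c_0$. Thus $S$ has gained the vertex $i$, and we repeat the step. ∎

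## 5 Algebras supported on a nodal order

In Sections 5.1–5.3, $\Lambda$ is a tame symmetric algebra with symmetrizing form $t$. We are given a surjection $\pi:\Lambda\to\mathcal O/z^{12}H$ with $\pi(e_i)\ne0$ for all $i$. We show that $\Lambda$ is a deformed Brauer graph algebra.

### 5.1 The kernel

The algebra $H/\mathfrak J$ is a product of matrix blocks, indexed by $p\in\mathbb Z/s$. We number them so that $\mathfrak J^\ell/\mathfrak J^{\ell+1}$ consists of the full matrix spaces in the positions $(p,p+\ell)$. We have $\mathfrak J^s=zH$.

Since $\dim(H/\mathfrak J)e_i\le2$, each vertex is of one of three kinds:

- a *single* vertex occupies one block of size $1$;
- a *double* vertex occupies two blocks of size $1$;
- a *split* vertex is one of the two diagonal idempotents of a block of size $2$.

Put $\mathfrak n=\ker\pi$ and $\bar{\mathfrak n}=(\mathfrak n+J^6)/J^6$.

**Lemma 5.1.**

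1. *If $e_i\bar{\mathfrak n}e_l\ne0$, then $i$ and $l$ are single.*
2. *The bimodule $\operatorname{top}\bar{\mathfrak n}$ has a basis of elements with pairwise distinct sources and pairwise distinct targets.*
3. *$J\bar{\mathfrak n}+\bar{\mathfrak n}J=\bar{\mathfrak n}^2$.*

*Proof.* Let $\mathfrak m\subseteq\mathfrak n$ be an ideal, with image $\bar{\mathfrak m}$ modulo $J^6$, and let $6\le\ell\le5+s$. The top of $\mathfrak m+J^\ell$ maps onto
$$\operatorname{top}\bar{\mathfrak m}\ \oplus\ \mathfrak J^\ell/\mathfrak J^{\ell+1}.$$
Suppose that the first summand gives an edge from $i$ to $l$. Choose $\ell$ so that the second summand gives a parallel edge. By Lemma 3.1, no third edge meets this double edge.

For part 1, let $\mathfrak m$ be generated by one element of $e_i\mathfrak ne_l$ outside $J^6$. If $i$ or $l$ is double or split, the second summand supplies a third edge. For part 2, take $\mathfrak m=\mathfrak n$.

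Suppose that part 3 fails. Then $\bar{\mathfrak n}/\bar{\mathfrak n}^2$ has a quotient bimodule $N$ with $JN+NJ=kw\ne0$. Factor out the kernel of $\mathfrak n\to N$ and pass to the corner on the single vertices. We obtain a tame algebra $C_0\ltimes N$. Here $C_0$ is the path algebra of an oriented cycle, modulo the paths going twelve times around it. The extension splits because these paths lift to elements of $\mathfrak n\cap J^6$.

Number the vertices along the cycle, write $a$ for its arrows, and let $w\in e_iNe_l$. By part 2, at most two products of an arrow and a generator of $N$ can be nonzero. They are $na$ and $an'$, where $n$ goes from $i$ to $l-1$ and $n'$ goes from $i+1$ to $l$. Grade the algebra by giving the arrows degree $1$ and the generators of $N$ degree $20$. Consider graded modules of the shape
$$\begin{array}{ccccccccccc}
&&&&X_0&\to&X_1&\to&X_2&\to&\cdots\\
&&&&\downarrow{\scriptstyle n}&&\downarrow{\scriptstyle n'}\\
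\cdots&\to&Y_{-1}&\to&Y_0&\to&Y_1
\end{array}$$
with at most five spaces in each row. Here $X_0$ is at the vertex $i$ and $Y_1$ is at the vertex $l$.

If only one of the two products is nonzero, omit the other vertical map. There are then no relations, and we obtain the representations of a wild tree, with arms of lengths $1,3,4$.

If both products are nonzero, the only relation is that the square commutes up to a scalar. Take dimensions $(4,6,4,2,1)$ for $X_0,\dots,X_4$ and $(2,4,6,4)$ for $Y_{-2},\dots,Y_1$. The Tits form is $145-162+16=-1$.

In both cases, multiples of one dimension vector give quadratically many parameters. Only finitely many graded modules of a fixed graded dimension have the same underlying module [11]. This contradicts (T1). ∎

### 5.2 Choice of arrows

We now construct $Q$. Its vertices are the single vertices, the double vertices and the pairs of split vertices. For each pair, one of its two idempotents is taken as a special loop $\varepsilon$.

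Put $H$ in block matrix form, with the $e_i$ diagonal. For a block of size $1$ let $u_p=v_p=1$. For a block of size $2$ let $u_p=(1,-1)^T$ and $v_p=(1,1)$, so that $v_pu_p=0$ and $v_p\varepsilon u_p=1$ for $\varepsilon=\operatorname{diag}(1,0)$. Let $a_p^0$ have the entry $u_pv_{p+1}$ in position $(p,p+1)$, multiplied by $z$ when $p=s$, and zeros elsewhere. Lifts $a_p\in\Lambda$ of these elements are the *main arrows*. Together with the special loops they form one $g$-orbit, in cyclic order.

Lift the basis of Lemma 5.1(2) to elements of $\mathfrak n$, called *side arrows*. They form disjoint cycles and chains on the single vertices. Close each chain, including each isolated vertex, by a *dummy* side arrow which represents $0$. The resulting cycles are the other $g$-orbits.

The arrows generate $\Lambda$. A straight path is called *main* or *side* according to its orbit. A *break* is a product $\alpha f(\alpha)$ with $\alpha$ non-special. We always simplify $\varepsilon^2$ to $\varepsilon$.

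Give special loops, main arrows and side arrows *heights* $0$, $1$ and $3$ respectively. The main paths of height $\ell$ give a basis of $\mathfrak J^\ell/\mathfrak J^{\ell+1}$.

A break of two main arrows lies in $\mathfrak n$. Modulo $J^6$ it is therefore a combination of nontrivial side paths. Any other break consists of one main and one side arrow. By Lemma 5.1(3), modulo $J^6$ it is a combination of side paths of length at least $2$.

Thus every break is a combination of paths of greater height. Since $J$ is nilpotent, every path is a combination of straight paths of at least the same height.

The next normalization is similar to the one used for biserial algebras in [24].

**Lemma 5.2.** *The arrows can be modified so that every break $\alpha f(\alpha)$ is a combination of straight paths which begin with $\bar\alpha$ and have greater height. The main paths which occur have height at least $6$. Moreover,*
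$$\pi(a_p)\equiv a_p^0\pmod{\mathfrak J^5},\qquad \pi(b)\in\mathfrak J^6,\qquad b\notin J^6\tag{5.1}$$
*for all $p$ and all non-dummy side arrows $b$.*

*Proof.* Initially (5.1) holds. Whenever it holds, applying $\pi$ bounds the heights of the main paths in the expansion of a break. They are at least $6$, and at least $7$ if the break contains a side arrow.

Suppose that, for some $h\geq1$, every break has an expansion in which the terms beginning with $\alpha$ exceed it in height by at least $h$. Write the sum of these terms as $\alpha y_\alpha$. Replace $f(\alpha)$ by $f(\alpha)-y_\alpha$, simultaneously for all non-special $\alpha$. If the break contains a dummy arrow, take $y_\alpha=0$.

Each arrow changes by paths of greater height, so the filtration by height is unchanged. A main arrow changes by side paths or by main paths of height at least $5$. A side arrow changes by main paths of height at least $6$. Hence (5.1) is preserved.

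The substitution cancels $\alpha y_\alpha$ and introduces the term $-y_{f^{-1}(\alpha)}f(\alpha)$. The paths in $y_{f^{-1}(\alpha)}$ begin with $\bar\alpha$. So each new path is either straight and begins with $\bar\alpha$, or contains a break and can be raised in height. All other changes exceed the original break in height by more than $h$. Thus $h$ has increased. By nilpotency, the process ends. ∎

### 5.3 Relations

**Lemma 5.3.** *The form $t$ vanishes on every closed path of height at least $6$ which contains a break when read cyclically. Consequently, every path of height at least $6$ containing a break is zero in $\Lambda$.*

*Proof.* Use descending induction on the height and, for equal heights, induction on the number of special loops. Such a closed path has at least three arrows. If it has exactly three non-special arrows, two of them are consecutive side arrows.

Suppose first that some consecutive pair of arrows is straight. Then we can find consecutive arrows $\gamma,\alpha,\beta$ such that $\gamma\alpha$ is straight and $\alpha\beta$ is a break.

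If $\gamma$ is special, then $\gamma=\bar\alpha$, and Lemma 5.2 gives $\gamma\alpha\beta=\alpha\beta$. So we may delete $\gamma$. If $\gamma$ is not special, expand $\alpha\beta$ by Lemma 5.2. The resulting paths have greater height and contain the break $\gamma\bar\alpha$.

If no consecutive pair is straight, there are at least four arrows. Expand the first two. The third and fourth still form a break, and the height has increased.

The last assertion follows because $t$ is nondegenerate. ∎

**Proposition 5.4.** *$\Lambda$ is a deformed Brauer graph algebra. Its Brauer graph has a vertex incident with all edges.*

*Proof.* Let $\mathfrak d$ be the span of the main paths of height at least $6$. By Lemma 5.3 it is an ideal, and it is annihilated on both sides by the side arrows.

*Step 1: the main orbit.* Let $C$ be the closed straight path which goes once around this orbit. A main path of height $12s-1$ has nonzero image under $\pi$, so it pairs nontrivially with some path under $t$. By Lemma 5.3, $t(C^m)\ne0$ for some $m$ with $ms\ge11$. Take the largest such $m$ as the multiplicity, and put $L=ms$. Rescale a main arrow so that $t(C^m)=1$.

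Call a main path a *core* if it begins and ends with non-special arrows. Let $w,w'$ be cores of total height at least $6$, and let $e,e'$ be primitive idempotents at the two ends of $w$. Lemma 5.3 gives
$$t(ewe'w')=\begin{cases}\pm t(C^h)&\text{if $w,w'$ together make exactly $h$ turns of the orbit,}\\0&\text{otherwise.}\end{cases}\tag{5.2}$$
The signs come from the idempotents complementary to the special loops.

Main paths of height greater than $L$ pair to zero with every path, so they vanish. Those of height $L$ therefore lie in the socle, and $t(B_\alpha)=1$.

At a vertex with a special loop, let $w$ be the core of height $L$. It commutes with $\varepsilon$, because the socle of a symmetric algebra has no off-diagonal components. Also $t(w)=0$ by Lemma 5.3. So $\varepsilon w=w\varepsilon$ and $w-\varepsilon w$ span the two socles at this vertex.

*Step 2: the side orbits.* Start at the source of a non-dummy side arrow. Let $\sigma$ be the longest side path from there which is not in $\mathfrak d$; it is nontrivial by (5.1). Let $b$ be the next side arrow. Then $\sigma b\in\mathfrak d$ is annihilated by side arrows. By Lemma 5.3 it is also annihilated by main arrows. Hence it lies in the socle.

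We claim that $\sigma b\ne0$. Let $\mathfrak a$ be the span of the nontrivial side paths and the main paths of height at least $3$. If $\sigma b=0$, then $\sigma\mathfrak a=0$, so $\sigma\in\mathfrak a^\perp$, where orthogonality refers to $t$.

On the other hand, let $y\in\mathfrak d^\perp$. Then $y\mathfrak d=0$, so $\pi(y)\mathfrak J^6\subseteq\mathfrak J^{12s}$ and $\pi(y)\in\mathfrak J^3$. Expanding $y$ in straight paths gives $y\in\mathfrak a$. Thus $\mathfrak d^\perp\subseteq\mathfrak a$, and so $\mathfrak a^\perp\subseteq\mathfrak d$. This contradicts $\sigma\notin\mathfrak d$.

So $\sigma b$ is a closed path with $t(\sigma b)\ne0$, and its orbit contains no dummy arrow. Its rotations are nonzero, while all longer side paths from the same starting point vanish. It follows that its length is the same for every starting point in the orbit. This defines the multiplicity. Rescale one arrow in each such orbit so that $t(B_\alpha)=1$.

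The remaining dummy arrows are loops, to which we give multiplicity $1$. Apart from these loops, we now have $B_\alpha=B_{\bar\alpha}$ throughout.

*Step 3: linear independence.* The paths listed in Proposition 2.2 span $\Lambda$, where at each vertex we choose a main path $B_\alpha$. Take a linear relation among them, and apply $\pi$ modulo $\mathfrak J^6$. This removes the trivial paths and the main paths of height less than $6$.

Suppose that a side path occurs. Take a shortest one from a given vertex, and multiply on the right by its complement in $B_\alpha$. This annihilates $\mathfrak d$ and all longer side paths, and gives a contradiction.

What remains is a relation among elements $ewe'$, with $w$ a core. If a core of height less than $L$ occurs, take a shortest one and multiply by its complementary core. By (5.2) its coefficient is zero. Finally, the socle elements are independent by Step 1.

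*Step 4: the breaks.* Fix a break $\alpha\beta$ and put $\gamma=f^{-1}(\alpha)$. This is the last arrow of $B_{\bar\alpha}$. If $\alpha$, $\beta$ or $\bar\alpha$ is a dummy arrow, then $\alpha\beta=0$. Assume now that none of them is, and that $\alpha\beta$ is not in the socle.

Suppose that $\bar\alpha$ is a side arrow. Take the shortest path in the expansion of $\alpha\beta$, and let $w^*$ be its complement in $B_{\bar\alpha}$. Then $t(\alpha\beta w^*)\neq0$. By Lemma 5.3, $w^*=\gamma$ and $\beta$ is a main arrow. So $f(\beta)=\gamma$, and $\alpha\beta$ is a multiple of $B'_{\bar\alpha}$ modulo the socle.

Suppose instead that $\bar\alpha$ belongs to the main orbit, so that $\alpha\beta\in\mathfrak d$. Choose a primitive idempotent $e'$ such that $\alpha\beta e'$ is not in the socle. Let $w^*$ be complementary to the shortest core in its expansion. This core $w^*$ ends with $\gamma$, and (5.2) gives $t(\alpha\beta e'w^*)\ne0$. So $t$ is nonzero on $\alpha\beta w^*$ or on $\alpha\beta\varepsilon w^*$.

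We show that $w^*=\gamma$ and $f(\beta)=\gamma$. If $\beta$ is a side arrow, this follows at once from the height bound in Lemma 5.3.

Let $\beta$ be a main arrow. Then all paths in the expansion of $\gamma\alpha$ have height at least $6$. Indeed, either $\alpha$ is a side arrow, or it ends at a vertex where no side path ends. Let $\delta$ be the non-special arrow which precedes $\gamma$ in our closed path. A special loop between them can be deleted, since $\varepsilon\gamma\alpha=\gamma\alpha$.

If $\delta\gamma$ is straight, then $\delta\bar\gamma$ is a break, so $\delta\gamma\alpha=0$ by Lemma 5.3. Hence $\delta\gamma$ is a break. If $\delta$ lies in $w^*$, this break is disjoint from $\alpha\beta\in\mathfrak d$, and Lemma 5.3 again gives zero. Therefore $\delta=\beta$, as required.

When $\beta$ ends at a vertex with a special loop, the equality $\varepsilon\gamma\alpha=\gamma\alpha$ also forces $e'=\varepsilon$. In all cases we obtain
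$$\alpha f(\alpha)=\lambda_\alpha B'_{\bar\alpha}+\mu_\alpha B_\alpha .$$
Here $\lambda_\alpha=t(\alpha f(\alpha)f^2(\alpha))$ if $f^3(\alpha)=\alpha$, and $\lambda_\alpha=0$ otherwise. In particular, $\lambda$ is constant on faces. Clearly $\mu_\alpha=0$ unless $\alpha f(\alpha)$ is closed.

Main arrows have weight at most $1/11$, and non-dummy side arrows have weight at most $1/2$. No two side arrows are consecutive in a face. So the weight conditions of Section 2.1 hold.

Finally, let each dummy loop represent the socle element $B_{\bar\alpha}$ at its vertex. Relations (1)–(3) then hold. Relation (4) follows by rewriting with them, since $J$ is nilpotent and straight paths of weight greater than $1$ vanish. We obtain a surjection $D\to\Lambda$, which is bijective by Step 3. The main orbit passes through every vertex of $Q$, which proves the last assertion. ∎

### 5.4 The classification

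**Theorem 5.5.** *There is a constant $c$, independent of the field and of the number of simple modules, with the following property. Let $\Lambda$ be a connected symmetric algebra with a Cartan invariant greater than $c$. Then the following conditions are equivalent.*

1. *$\Lambda$ is tame.*
2. *$\Lambda$ is derived equivalent to a deformed Brauer graph algebra.*
3. *$\Lambda$ is derived equivalent to an algebra which degenerates to a Brauer graph algebra.*

*If they hold and $\Lambda$ has $n$ simple modules, the equivalence in (2) can be obtained from at most $n-1$ elementary tilting complexes. The Brauer graph can be chosen to have a vertex incident with all edges.*

*Proof.* Let $\Lambda$ be tame. By Lemma 3.2, $\dim e_i\Lambda e_j\le4\dim e_j\Lambda e_j$. So for $c$ large enough there is a long vertex of depth $m_0$. Propositions 4.5 and 5.4 give (2) and the final assertions.

Proposition 2.2 shows that (2) implies (3). By [10, 25] and (T2), (3) implies (1). ∎

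**Corollary 5.6.** *The Cartan invariants of a tame symmetric algebra $\Lambda$ are at most $16\dim Z(\Lambda)+c'$, where $c'$ is an absolute constant. Hence only finitely many Cartan matrices occur in its derived equivalence class.*

*Proof.* We may assume that $\Lambda$ is connected. Suppose that $j$ is a long vertex of depth $m_0$. Proposition 4.5 changes neither $e_j\Lambda e_j$ nor the centre, so we may assume that $\Lambda$ is as in Proposition 5.4. Its basis shows that $\dim e_j\Lambda e_j\le4m$, where $m$ is the largest multiplicity.

For $6\le h<m$, add up the closed straight paths which go $h$ times around an orbit of multiplicity $m$. At a vertex with a special loop use $\varepsilon w+w\varepsilon-w$ instead, where $w$ is the core making $h$ turns. These sums are linearly independent, and they are central by Lemma 5.3. So $\dim Z(\Lambda)\ge m-6$.

At all other vertices, $\dim e_j\Lambda e_j$ is bounded by an absolute constant. Lemma 3.2 now bounds the off-diagonal entries. The last assertion follows because the centre and the number of simple modules are derived invariants. ∎

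**Remark 5.7.** The hypothesis on the Cartan invariants cannot be omitted. By Proposition 2.2, the Cartan matrix of a deformed Brauer graph algebra has the form $XX^T$ with $X$ integral. Each vertex of $\Gamma$ contributes as many equal columns as its multiplicity, and each special loop contributes one column with entries $1,-1$. The trivial extension of a path algebra of type $E_6$ is symmetric and of finite type. Its Cartan form is the root lattice $E_6$, which does not embed in any $\mathbb Z^N$.
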